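\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}

\begin{document}

\title{Real enumerative geometry for flags with three steps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A Schubert problem asks for the flags of linear subspaces which have prescribed positions with respect to several given flags. It is \emph{fully real} if the given flags can be chosen real and general so that every solution is real. Sottile~\cite{So97} proved this for the 42 planes meeting nine planes in $\PP^5$, and deduced it for the planes meeting nine Veronese surfaces. He also proved it for five Schubert varieties in any flag variety when three of them are special, and he asked whether all Schubert problems on flag varieties are fully real.

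For Grassmannians the answer is yes. Special Schubert conditions were treated in~\cite{So99} and arbitrary ones by Vakil~\cite{Va1,Va2}. Mukhin, Tarasov, and Varchenko~\cite{MTV} later showed that flags osculating a real rational normal curve always serve.

Much less is known for flags with more than one step. Problems whose conditions, with at most one exception, have codimension one are fully real~\cite{So00}. Osculating flags may fail to give real solutions~\cite{So00,RSSS}, although they succeed for certain problems on flags consisting of a hyperplane and a subspace of codimension two~\cite{EGSV}. Coskun~\cite{Co} found a geometric Littlewood--Richardson rule for two steps. His degenerations are adapted to the problem at hand, whereas Vakil's argument for reality uses one sequence of degenerations for all components at once. A rule of the latter kind for two steps was conjectured in~\cite{CV}. For three steps, Knutson and Zinn-Justin~\cite{KZJ} proved a puzzle rule by algebraic methods. The rule of Hodges and Yin~\cite{HY} for all flag varieties comes from a degeneration, but one with ramification, so it does not make all solutions real. As far as we know, Sottile's question has not been answered even for two steps.

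We show that \emph{every Schubert problem on every flag variety with at most three steps is fully real}. There is no restriction on the dimensions or on the number and kind of conditions, and one choice of real flags serves for all these problems at once (Theorem~\ref{thm:main}). In an arbitrary flag variety, we extend Sottile's theorem on five Schubert varieties: any number of special ones are allowed, and each of the other two may be replaced by any number of Schubert varieties coming from a flag variety with three steps (Theorem~\ref{thm:any}). We do not settle the question for all problems with four or more steps.

The plan is that of Sottile and Vakil, to degenerate an intersection of two Schubert varieties without introducing multiplicities. The new point is that all the intermediate cycles have smooth models, which are varieties of filtered representations of a quiver of type $E_8$. On these models each degeneration is cut out by a determinant of degree at most one in every variable.

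In \S 2 we explain how such degenerations give real solutions. In \S 3 we state our results and reduce them to one lemma. The quiver is introduced in \S 4, and the lemma is proved in \S 5.

\section{Real Degenerations}

This section is a form of Vakil's Schubert induction~\cite{Va2} which allows us to replace a cycle by a birational model between two degenerations.

\subsection{Fully real maps}
Varieties are reduced and complex, and both varieties and maps are defined over $\R$. Irreducible means irreducible over $\C$. Let $\Sigma$ be smooth and irreducible. A map $f\colon Y\to\Sigma$ with $\dim Y\le\dim\Sigma$ is \emph{fully real} if $\Sigma(\R)$ has a nonempty open subset, in the classical topology, over which all points of $Y$ are real. Such a subset is Zariski dense. We may therefore discard components of $Y$ which do not dominate $\Sigma$, and replace the others by varieties birational to them over $\Sigma$.

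\begin{lemma}\label{lem:lift}
Let $\Sigma'\subset\Sigma$ be a smooth irreducible hypersurface. Let $f\colon Y\to\Sigma$ be proper, where $Y$ has pure dimension $\dim\Sigma$ and no component of $Y$ maps into $\Sigma'$. Suppose that each component of $f^{-1}(\Sigma')$ which dominates $\Sigma'$ has multiplicity one. If $f^{-1}(\Sigma')\to\Sigma'$ is fully real, then so is $f$.
\end{lemma}

\begin{proof}
By generic smoothness, there is a real point $s\in\Sigma'$ whose scheme-theoretic fibre consists of finitely many reduced real points. At each of them $df$ is injective, so $Y$ is smooth there and $f$ is a local isomorphism. As $f$ is proper, it is a trivial covering over a small ball about $s$. Complex conjugation preserves each sheet, so the fibres over real points of this ball are real.
\end{proof}

Let $V=\C^N$ and let $\Fl$ be its variety of complete flags. A \emph{flag variety} $X$ with $k$ steps consists of the chains $E_1\subset\dots\subset E_k\subset V$ of given dimensions. We write $\Omega$ for a Schubert condition on $X$ and $\Omega F$ for its Schubert variety with respect to $F\in\Fl$. A \emph{Schubert problem of length $m$} is a list $\Omega^1,\dots,\Omega^m$ whose codimensions sum to $\dim X$. Its incidence variety
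\[
 \{(F^1,\dots,F^m,E)\mid E\in\Omega^1F^1\cap\dots\cap\Omega^mF^m\}
\]
has the same dimension as $\Fl^m$. A finite collection of such problems, possibly on different flag varieties of $V$, is \emph{fully real} if the disjoint union of their incidence varieties is fully real over $\Fl^m$. By Kleiman's theorem~\cite{Kl}, there are then real flags for which all the intersections are transverse and consist of real points.

\subsection{Split pairs}
We use a variant of the order of degeneration in~\cite{Va1}. For $1\le i\le n\le N$, set
\[
 \Sigma_{n,i}=\{(F,G)\in\Fl^2\mid F_j=G_j\text{ for }j\ge n,\text{ and }G_{i-1}\subset F_{n-1}\}.
\]
This is a tower of projective bundles. For $i<n$, the hypersurface $\Sigma_{n,i+1}\subset\Sigma_{n,i}$ is the zero scheme of the map of line bundles
\begin{equation}\label{eq:section}
 G_i/G_{i-1}\longrightarrow F_n/F_{n-1}.
\end{equation}
Since $\Sigma_{n,n}=\Sigma_{n-1,1}$, these varieties form a chain from $\Sigma_{N,1}=\Fl^2$ down to the diagonal $\Sigma_{1,1}$, each a smooth hypersurface in the one before.

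Let $\Sigma$ be a member of the chain, and let $\Xi$ be an irreducible projective $GL(V)$-variety with an equivariant map to $\Sigma\times X$. Call $\Xi$ a \emph{family} over $\Sigma$ if this map is generically finite and $\Xi$ maps onto $\Sigma$. Otherwise call it \emph{negligible}. Two families are \emph{equivalent} if they are birational over $\Sigma\times X$.

Every family over the diagonal is equivalent to a Schubert family $\{(F,E)\mid E\in\Omega F\}$. Indeed, its image is the closure of an orbit in $\Fl\times X$, and the map has degree one because stabilizers on $\Fl\times X$ are connected.

We define \emph{split} families recursively. Every family over the diagonal is split. If $\Sigma'$ follows $\Sigma$ in the chain, then a family $\Xi$ over $\Sigma$ is split when each component of the divisor $\Xi|_{\Sigma'}$ which is not negligible over $\Sigma'$ is defined over $\R$, has multiplicity one, and is equivalent to a split family.

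A pair $\Omega,\Omega'$ of Schubert conditions \emph{splits} if the irreducible variety
\begin{equation}\label{eq:rich}
 \{(F,G,E)\mid E\in\Omega F\cap\Omega'G\}
\end{equation}
is either negligible or equivalent to a split family over $\Fl^2$. The Schubert conditions reached over the diagonal are the \emph{limits} of the pair. A projection of flag varieties is a locally trivial fibration with irreducible fibres. Thus the inverse image of a split pair splits, and its limits are the inverse images of the limits.

\begin{lemma}\label{lem:induct}
Let $\mathcal P$ be a finite collection of Schubert problems $\Omega^1,\dots,\Omega^m$ in each of which the pair $\Omega^1,\Omega^2$ splits. Let $\mathcal P'$ consist of the problems $\Omega,\Omega^3,\dots,\Omega^m$ obtained by replacing this pair by one of its limits. If $\mathcal P'$ is fully real, then so is $\mathcal P$.
\end{lemma}

\begin{proof}
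Fix a problem in $\mathcal P$. For a variety $\Xi$ over $\Sigma\times X$, let $\Xi^+$ consist of those $(\xi,F^3,\dots,F^m)$ such that the image of $\xi$ in $X$ lies in $\Omega^jF^j$ for all $j\geq3$. This is a locally trivial fibration over $\Xi$ whose fibre is a product of Schubert varieties. So passing from $\Xi$ to $\Xi^+$ respects components, multiplicities, and birational maps.

If $\Xi$ is a family or a component met in the splitting of $\Omega^1,\Omega^2$, then $\Xi^+$ is proper over $\Sigma\times\Fl^{m-2}$ and has the same dimension. It does not dominate this variety when $\Xi$ is negligible.

Let $Y_\Sigma$ be the disjoint union of the $\Xi^+$, for all problems in $\mathcal P$ and all families over $\Sigma$ which occur in their splittings. When $\Sigma$ is the diagonal, $Y_\Sigma$ is fully real by hypothesis. Lemma~\ref{lem:lift} carries this property up the chain to $\Sigma=\Fl^2$, where it is the assertion.
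\end{proof}

\subsection{Special conditions}
A Schubert condition is \emph{special} if it is the inverse image of a condition on a Grassmannian whose partition is one row or one column. The next lemma adapts the use of Pieri-type formulas in~\cite[\S 2.3]{So97}.

\begin{lemma}\label{lem:pieri}
In any flag variety, a pair $\Omega,\Omega'$ splits if $\Omega'$ is special.
\end{lemma}

\begin{proof}
We may assume that~\eqref{eq:rich} is a family. Form a tree with this root, in which the children of $\Xi\subset\Sigma\times X$ are the complex components of $\Xi|_{\Sigma'}$ that dominate $\Sigma'$. Every branch reaches the diagonal, and so ends in a Schubert family. By specialization, $[\Omega]\cdot[\Omega']$ is the sum of the Schubert classes at the leaves, each weighted by the product of the multiplicities along its branch.

Every coefficient in this product is $0$ or $1$~\cite{LS,So96}. Hence all multiplicities are one, and different leaves carry different Schubert families. Complex conjugation acts on the tree and preserves each Schubert family. It therefore fixes every leaf, and so every vertex.
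\end{proof}

\section{Flag varieties with three steps}

\begin{thm}\label{thm:main}
For all $N$ and $m$ there are real complete flags $F^1,\dots,F^m$ in $\C^N$ with the following property. For every flag variety of $\C^N$ with at most three steps and every Schubert problem $\Omega^1,\dots,\Omega^m$ on it, the intersection
\[
 \Omega^1F^1\cap\dots\cap\Omega^mF^m
\]
is transverse and all of its points are real.
\end{thm}

\begin{thm}\label{thm:any}
A Schubert problem on an arbitrary flag variety is fully real if its conditions can be sorted into three groups, possibly empty, as follows. Each of the first two groups either has a single member or is the inverse image of a list of conditions on a flag variety with at most three steps, which may depend on the group. The third group consists of special conditions.
\end{thm}

Sottile's passage from planes to Veronese surfaces applies in this generality.

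\begin{cor}\label{cor:ver}
Consider a Schubert problem on flags in $\PP^5$ with at most three steps. Suppose that $r$ of its conditions each require a point, line, or plane of the flag to meet a given plane. The problem remains fully real when these $r$ planes are replaced by Veronese surfaces.
\end{cor}

\begin{proof}
As in~\cite[\S 3]{So97}, let $\mathcal V(t)$ be a real flat family of Veronese surfaces in which $\mathcal V(0)$ is a reduced union of four real planes. Over $\Sigma=\mathbb A^1\times GL_6^r\times\Fl^{m-r}$, let $Y$ parameterize points $x_j\in g_j\mathcal V(t)$, for $1\le j\le r$, together with a flag whose relevant members contain the $x_j$ and which satisfies the other conditions. Then $Y$ is proper over $\Sigma$ and has the same dimension. It is a locally trivial fibration over the $r$th fibre power of $\mathcal V$, so its fibre over $t=0$ is reduced.

Let $K_1,\dots,K_r$ be the planes given by Theorem~\ref{thm:main}. A real $g_j$ near a general projection onto $K_j$ carries all four planes of $\mathcal V(0)$ near $K_j$. Each of the $4^r$ resulting Schubert problems then has only real solutions. Thus $Y$ is fully real over $t=0$, and Lemma~\ref{lem:lift} applies.
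\end{proof}

Both theorems rest upon the following lemma.

\begin{lemma}\label{lem:split}
On a flag variety with at most three steps, every pair of Schubert conditions splits.
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:any} using Lemma~\ref{lem:split}]
For general real flags, a Schubert problem of length at most two has at most one solution, which must be real. So any finite collection of these is fully real. Theorem~\ref{thm:main} follows by induction on $m$, applying Lemma~\ref{lem:induct} to the collection of all problems of length $m$ with at most three steps.

For Theorem~\ref{thm:any}, add trivial conditions so that the first two groups are nonempty. Lemma~\ref{lem:induct} may be applied to any two of the $m$ positions. By Lemma~\ref{lem:split}, it reduces each of the first two groups to a single condition. By Lemma~\ref{lem:pieri}, it then absorbs the special conditions one at a time. What remains is a finite collection of problems of length two.
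\end{proof}

\section{Ladders and the quiver $E_8$}

\subsection{Filtered representations}
Let $Q$ be the following quiver of type $E_8$:
\[
\begin{array}{ccccccccccccc}
 0&\to&1&\to&2&\to&3&\to&4&\to&b&\to&c\\
 &&&&&&&&\downarrow\\
 &&&&&&&&a
\end{array}
\]
For a dimension vector $d$, the group $\prod_xGL(d_x)$ acts on the affine space $\Rep(d)$ of representations of $Q$. We use these standard facts about Dynkin quivers~\cite{BGP,Ri}.

\begin{enumerate}
\item[(Q1)] The form $\langle d,e\rangle=\sum_xd_xe_x-\sum_{x\to x'}d_xe_{x'}$ equals $\dim\Hom(M,M')-\dim\Ext(M,M')$ when $M,M'$ have dimensions $d,e$. The quadratic form $q(d)=\langle d,d\rangle$ is positive definite.
\item[(Q2)] There are finitely many orbits in $\Rep(d)$, and the orbit of $M$ has codimension $\dim\Ext(M,M)$.
\item[(Q3)] Call $d\geq0$ a \emph{root} if $q(d)=1$. There is one indecomposable $R_d$ for each root $d$, and there are no others. We have $\End R_d=\C$, and the orbit of $R_d$ is dense.
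\item[(Q4)] The indecomposables have a total order in which $\Hom(R,R')\ne0$ implies $R\le R'$, and $\Ext(R',R)\neq0$ implies $R<R'$.
\end{enumerate}

Let $y=(y_1,\dots,y_l)$ be a sequence of dimension vectors with sum $d$. A \emph{filtration of type $y$} of $M\in\Rep(d)$ is a chain of subrepresentations $0=T_0\subset\dots\subset T_l=M$ in which $T_j/T_{j-1}$ has dimension $y_j$. The variety $Z(y)$ of pairs $(M,T)$ is familiar from the work of Lusztig~\cite{Lu} and Reineke~\cite{Re}. It is a homogeneous vector bundle over a product of flag varieties, whose fibre is the space of block upper triangular representations. Thus it is smooth and irreducible, and at its general point $T_j/T_{j-1}\cong R_{y_j}$ whenever $y_j$ is a root.

Forgetting a term of the filtration replaces two consecutive entries $p,p'$ of $y$ by their sum. Locally on its target, this map is the product of a smooth variety with
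\[
 \mu\colon Z(p,p')\longrightarrow\Rep(p+p').
\]
Here $\dim Z(p,p')=\dim\Rep(p+p')+\langle p,p'\rangle$.

\begin{lemma}\label{lem:roots}\
\begin{enumerate}
\item Let $d$ be a root and $\Theta\subset\Rep(d)$ an irreducible invariant hypersurface. There are roots $p,p'$ with $d=p+p'$ such that $\mu$ maps $Z(p,p')$ birationally onto $\Theta$. The general point of $\Theta$ is $R_p\oplus R_{p'}$, and there is an exact sequence $0\to R_{p'}\to R_d\to R_p\to0$.
\item Let $p,p'$ be roots with $\Ext(R_{p'},R_p)\ne0$. Either the fibres of $\mu$ have positive dimension, or $p+p'$ is a root and $\mu$ is birational.
\end{enumerate}
\end{lemma}

\begin{proof}
First note that $\mu$ is generically injective if $\Hom(R_p,R_{p'})=0$. Indeed, if $T,T'\subset M$ are both isomorphic to $R_p$ with quotient $R_{p'}$, then $T\to M/T'$ is zero, so $T=T'$.

(1) By (Q2), $\Theta$ is the closure of the orbit of some $M$ with $\dim\Ext(M,M)=1$. Then $\dim\End M=q(d)+1=2$. So $M=R_p\oplus R_{p'}$, with no nonzero maps between the two summands. Name them so that $\Ext(R_p,R_{p'})=\C$ and $\Ext(R_{p'},R_p)=0$. The general point of $Z(p,p')$ is then a direct sum, so $\mu$ is birational onto $\Theta$. The middle term of a nonsplit extension of $R_p$ by $R_{p'}$ degenerates properly to $M$. Its orbit is therefore dense, and it is $R_d$.

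(2) By (Q4), $\Ext(R_p,R_{p'})=0$ and $\Hom(R_{p'},R_p)=0$. Hence $\langle p,p'\rangle=\dim\Hom(R_p,R_{p'})$ and $\langle p',p\rangle<0$. If $\langle p,p'\rangle>0$, the fibres of $\mu$ have positive dimension. Otherwise $\mu$ is a generically injective map between irreducible varieties of the same dimension, and $0<q(p+p')=2+\langle p',p\rangle\le1$.
\end{proof}

\subsection{Ladders}
A \emph{$3$-flag} in a vector space $W$ is a chain of subspaces $A_1\subset A_2\subset A_3$, where equalities are allowed. A \emph{ladder} $(W;A,H,B)$ consists of two $3$-flags $A,B$ and a subspace $H$, with these inclusions:
\[
\begin{array}{ccccccc}
 B_1&\subset&B_2&\subset&B_3&\subset&W\\
 \cup&&\cup&&\cup&&\cup\\
 A_1&\subset&A_2&\subset&A_3&\subset&H
\end{array}
\]
A morphism of ladders is a linear map respecting all seven subspaces. This diagram, with commuting squares, is known to be derived equivalent to $E_8$ (see~\cite{La}). We need only the following explicit construction.

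Let $\xi,\eta,\zeta$ denote elements of $W/A_2$, $W/A_3$, $W/B_1$, respectively. Define a representation $M=M(W;A,H,B)$ of $Q$ by
\begin{gather*}
 M_0=W,\qquad M_1=W/A_1,\qquad M_a=W/A_2,\qquad M_c=W/B_1,\\
 M_k=\{(\xi,\zeta)\mid \xi\equiv\zeta \bmod B_k\}\quad\text{for }k=2,3,\\
 M_b=\{(\eta,\zeta)\mid \eta\equiv\zeta\bmod B_3\},\\
 M_4=\{(\xi,\eta,\zeta)\in M_a\oplus M_b\mid \xi\equiv\eta\bmod H\}.
\end{gather*}
The arrow $1\to2$ is $v\mapsto(v,v)$, the arrow $2\to3$ is the inclusion, and the arrow $3\to4$ is $(\xi,\zeta)\mapsto(\xi,\xi,\zeta)$. The other arrows are projections.

\begin{lemma}\label{lem:ladder}
This functor is an equivalence from ladders to the full subcategory of representations for which the maps
\[
 M_0\to M_1,\qquad M_0\to M_a,\qquad M_0\to M_c,\qquad M_3\to M_b
\]
are surjective and the maps
\[
 M_2\to M_a\oplus M_c,\qquad M_3\to M_a\oplus M_c,\qquad M_4\to M_a\oplus M_b
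\]
are injective.
\end{lemma}

\begin{proof}
The representation of a ladder has these properties. Conversely, suppose $M$ has them. Put $W=M_0$, and let $A_1,A_2,B_1$ be the kernels of its maps to $M_1,M_a,M_c$. Then $A_1\subset A_2\cap B_1$.

The spaces $M_2\subset M_3$ lie in $W/A_2\oplus W/B_1$ and contain the image of $W$. The quotient by that image is $W/(A_2+B_1)$, by way of $(\xi,\zeta)\mapsto\xi-\zeta$. So $M_2$ and $M_3$ have the stated form for unique subspaces $A_2+B_1\subset B_2\subset B_3$.

The kernel of $M_3\to M_b$ lies in the kernel $B_3/A_2$ of $M_3\to M_c$. It is thus $A_3/A_2$ for a unique $A_3$, and $M_b$ has the stated form. Lastly, $(\xi,\eta,\zeta)\mapsto\xi-\eta$ identifies the cokernel of $M_3\to M_a\oplus M_b$ with $W/A_3$. So $M_4$ has the stated form for a unique $H\supset A_3$. This construction is functorial and inverse to the first.
\end{proof}

Call these the \emph{ladder representations}. They form an open subset of $\Rep(d)$, and $d$ determines the dimensions of all eight spaces of the ladder. The maps in the proof therefore have constant rank, and both constructions work in families.

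For any representation $M$, let $\alpha\colon M_0\to M_a$ be the composition of the arrows from $0$ to $a$. Let $\delta(M)\colon M_4\to M_a\oplus M_b$ be given by the two arrows leaving $4$, and define
\[
 \varphi(M)\colon M_0\oplus M_4\to M_a\oplus M_b,\qquad (v,w)\mapsto(\alpha v,0)+\delta(M)w.
\]
Both maps are natural in $M$. For a dimension vector $d$, put
\[
 \rho(d)=d_0\qquad\text{and}\qquad\kappa(d)=d_a+d_b-d_4 .
\]
So $\delta$ is square when $\kappa=0$, and $\varphi$ is square when $\kappa=\rho$. For a ladder representation, $\delta$ is injective with cokernel $W/H$, and the class of $(\alpha v,0)$ in this cokernel is that of $v$. Consequently:
\begin{enumerate}
\item[$(*)$] If $T$ is a subrepresentation of a ladder representation, then $\kappa(\dim T)\ge0$. If $\kappa(\dim T)=0$, then $\delta(T)$ is bijective and the space of $T$ at the vertex $0$ lies in $H$.
\end{enumerate}

\subsection{One degeneration}
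Let $y$ be a sequence of dimension vectors with sum $d$, with each $\rho(y_j)\le1$, and let $W$ have dimension $n=\rho(d)$. Let $\cY(y)$ be the projective variety of pairs consisting of a ladder on $W$ and a filtration of type $y$ of its representation. At the vertex $0$, the filtration induces a complete flag $G$ of $W$.

By Lemma~\ref{lem:ladder}, an open subset of $Z(y)$ is a principal bundle over $\cY(y)$, with group $\prod_{x\ne0}GL(d_x)$. So $\cY(y)$ is smooth and irreducible, if it is not empty, and Lemma~\ref{lem:roots} applies to the forgetful maps among these varieties.

Suppose that all $\rho(y_j)=1$, that $\kappa(y_i)=1$, and that $\kappa(y_j)=0$ for $j\ne i$. Then $H$ is a hyperplane, and it contains $G_{i-1}$ by $(*)$. Choose bases adapted to the filtration, let $v_1,\dots,v_n$ be the basis of $W$, and let $Y_j=T_j/T_{j-1}$ be the diagonal blocks. Let $\Delta_j$ be the determinant of the matrix $\delta(M)$ augmented by the column $(\alpha v_j,0)$. Up to a unit, $\Delta_j$ is the image of $v_j$ in $W/H$. The matrix defining $\Delta_i$ is block triangular, so
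\begin{equation}\label{eq:det}
 \Delta_i\ =\ \pm\det\varphi(Y_i)\cdot\prod_{j\ne i}\det\delta(Y_j).
\end{equation}
Such a sequence $y$ is \emph{marked at $i$} if, in addition, every $y_j$ is a root. A sequence of roots with all $\rho(y_j)=1$ and all $\kappa(y_j)=0$ is \emph{plain}. In that case $H=W$.

\begin{lemma}\label{lem:step}
Let $y$ be marked at $i<n$, and suppose that $G_i\not\subset H$ at the general point of $\cY(y)$. Then the zero divisor of $G_i/G_{i-1}\to W/H$ is reduced. Let $D$ be a component of it at whose general point $G_{i+1}\not\subset H$. Then $D$ is defined over $\R$, and one of the following holds.
\begin{enumerate}
\item The map sending a point of $D$ to its ladder and its flag $G$ has fibres of positive dimension.
\item For some $y'$ marked at $i+1$, there is an equivariant birational map from $D$ to $\cY(y')$ which preserves the ladder and the flag $G$.
\end{enumerate}
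\end{lemma}

\begin{proof}
The divisor is defined by~\eqref{eq:det}, a polynomial on the affine space of block triangular representations. The displayed factors involve disjoint sets of variables. In each of their matrices, an entry of the arrow $4\to a$ or $4\to b$ occurs in only one row, and it occurs linearly. An entry of an arrow between $0$ and $4$ can occur only in the column $(\alpha v_i,0)$, again linearly. Thus $\Delta_i$ has degree at most one in every variable, and it has no repeated factor.

The component $D$ comes from an irreducible invariant hypersurface $\Theta\subset\Rep(y_j)$ on which the $j$th factor of~\eqref{eq:det} vanishes. We cannot have $j<i$, as $\delta(T_{i-1})$ is bijective by $(*)$. Nor can we have $j>i+1$, for then $\det\delta(Y_j)$ also divides $\Delta_{i+1}$, which gives $G_{i+1}\subset H$ on $D$. Write $y_j=p+p'$ as in Lemma~\ref{lem:roots}(1), and let $y''$ be obtained from $y$ by replacing $y_j$ with $p,p'$. Then $D$ is the birational image of $\cY(y'')$, and in particular it is defined over $\R$.

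Suppose $j=i$. As $\varphi(R_{y_i})$ is bijective, $\varphi$ is surjective on the quotient $R_p$. It is not bijective there, since otherwise it would be bijective on $R_{p'}$ and hence on the point $R_p\oplus R_{p'}$ of $\Theta$. So $\rho(p)>\kappa(p)$, while $\kappa(p)\geq0$ by $(*)$. Therefore
\[
 (\rho,\kappa)(p)=(1,0)\qquad\text{and}\qquad(\rho,\kappa)(p')=(0,1).
\]
Put
\[
 y'=(y_1,\dots,y_{i-1},\ p,\ p'+y_{i+1},\ y_{i+2},\dots,y_n).
\]
At a general point of $\cY(y'')$ we have $G_{i+1}\not\subset H$. By~\eqref{eq:det} for $y'$, the map $\varphi$ is then bijective on the subquotient of dimension $p'+y_{i+1}$. This subquotient is an extension of $R_{y_{i+1}}$ by $R_{p'}$. It does not split, because $\varphi(R_{p'})$ is not square. Thus $\Ext(R_{y_{i+1}},R_{p'})\neq0$, and Lemma~\ref{lem:roots}(2), applied to $\cY(y'')\to\cY(y')$, gives (1) or (2).

Suppose $j=i+1$. The same argument shows that $\delta(R_p)$ is surjective and not bijective, so $\kappa(p)<0$. Let $T$ be the new term of the filtration, of dimension $y_1+\dots+y_i+p$. By $(*)$, we have $\kappa(p)=-1$, the map $\delta(T)$ is bijective, and the space of $T$ at the vertex $0$ lies in $H$. That space cannot be $G_{i+1}$. Therefore
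\[
 (\rho,\kappa)(p)=(0,-1)\qquad\text{and}\qquad(\rho,\kappa)(p')=(1,1).
\]
Put
\[
 y'=(y_1,\dots,y_{i-1},\ y_i+p,\ p',\ y_{i+2},\dots,y_n).
\]
At a general point, $T/T_{i-1}$ is an extension of $R_p$ by $R_{y_i}$ on which $\delta$ is bijective. It does not split, because $\delta(R_{y_i})$ is not square. Again Lemma~\ref{lem:roots}(2) gives (1) or (2).
\end{proof}

\section{Splitting an intersection of two Schubert varieties}

Let $X$ be the variety of $3$-flags in $V$ of given dimensions. Since equalities are allowed, this includes the flag varieties with fewer steps.

Let $F$ be a complete flag. A \emph{tower} on $F$ is a sequence of $3$-flags $E^j$ in $F_j$, for $j$ in an interval, with the following property. For each consecutive pair there is a letter $u_j\in\{0,1,2,3\}$ such that $E^{j-1}_k=E^j_k$ for $k\le u_j$, while $E^{j-1}_k$ is a hyperplane in $E^j_k$ for $k>u_j$. The word $u$ is the \emph{type} of the tower.

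Given $E^{j-1}$ and $u_j$, the choices for $E^j$ form an iterated projective bundle, as one sees by choosing its largest member first. A general choice satisfies $E^{j-1}=E^j\cap F_{j-1}$. So the towers $E^0,\dots,E^N$ of a given type form a smooth irreducible variety, which maps birationally onto a Schubert variety by way of $E^N$. Every Schubert variety arises in this way.

\begin{proof}[Proof of Lemma~\ref{lem:split}]
For words $u,w$ and a plain sequence $y$ of length $n$, let $\Xi_n(u,y,w)$ be the variety of the following data:
\begin{itemize}
\item a pair $(F,G)\in\Sigma_{n,1}$, for which we write $W=F_n=G_n$;
\item a tower $A^0,\dots,A^n$ on $F$ of type $u$ and a tower $B^n,\dots,B^N$ on $G$ of type $w$, such that $(W;A^n,W,B^n)$ is a ladder;
\item a filtration $T$ of type $y$ of the representation of this ladder, which induces the flag $G$ on $W$.
\end{itemize}
When $y$ is marked at $i$, define $\Xi_{n,i}(u,y,w)$ in the same way, except that the first tower stops at $A^{n-1}$ and the ladder is $(W;A^{n-1},F_{n-1},B^n)$. Then $(F,G)\in\Sigma_{n,i}$ by $(*)$. Both varieties map to $X$ by way of $B^N$. We often omit $u,y,w$.

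For fixed $W$, each of these is a locally trivial fibration over $\cY(y)$ with smooth irreducible fibres. For the part of $G$ above $W$ and its tower, this is clear. For the rest, let $U$ be $F_n$ in the plain case and $F_{n-1}$ in the marked case. The complete flags of $U$ together with a tower of type $u$ form a smooth irreducible variety. It maps $GL(U)$-equivariantly onto a variety of $3$-flags in $U$, whose stabilizers are connected, so the fibres are smooth and irreducible. Thus $\Xi_n$ and $\Xi_{n,i}$ are smooth, irreducible, and projective, when they are not empty.

The lemma follows from four assertions, by induction along the chain of \S 2.2.
\begin{enumerate}
\item[(a)] The variety~\eqref{eq:rich} is birational over $\Fl^2\times X$ to some $\Xi_N$.
\item[(b)] If $\Xi_n$ is a family over $\Sigma_{n,1}$, it is equivalent to some $\Xi_{n,1}$.
\item[(c)] If $\Xi_{n,i}$ is a family over $\Sigma_{n,i}$ and $i<n$, its restriction to $\Sigma_{n,i+1}$ is reduced, and each component is negligible or equivalent to some $\Xi_{n,i+1}$.
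\item[(d)] If $\Xi_{n,n}$ is a family over $\Sigma_{n,n}$ and $n>1$, it is equivalent to some $\Xi_{n-1}$.
\end{enumerate}
All the birational maps that we construct are defined over $\R$.

\medskip
(a) Let $u$ and $v$ be the types of the towers for $\Omega$ and $\Omega'$. If $E$ lies in the open cell of $\Omega'G$, a basis adapted to both $E$ and $G$ decomposes $(V;E,V,E)$ into $N$ ladders of dimension one. By Lemma~\ref{lem:ladder}, their representations have only scalar endomorphisms. So their dimension vectors form a plain sequence $y$, and we obtain a filtration of type $y$ which induces $G$.

Consider the open subset of $\Xi_N(u,y,\emptyset)$ on which every $T_j$ is a ladder representation. There $A^N=B^N$, by dimension. By Lemma~\ref{lem:ladder}, $T_j=M(G_j;E^j,G_j,E^j)$ for a tower $E^0,\dots,E^N=B^N$ on $G$ of type $v$, and this tower determines $T$. So the open subset maps injectively to the variety of flags $F,G$ with towers of types $u,v$ ending in the same $3$-flag. By the previous paragraph its image is dense. That variety is birational to~\eqref{eq:rich}, which proves (a).

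\medskip
(b) Put $H=F_{n-1}$. The identity of $W$ induces a morphism
\[
 \pi\colon M'=M(W;A^{n-1},H,B^n)\longrightarrow M=M(W;A^n,W,B^n).
\]
As $\Xi_n$ dominates $\Sigma_{n,1}$, we have $G_1\not\subset H$ at its general point.

Suppose $u_n=3$. Then $A^{n-1}=A^n$, and $M'$ is a subrepresentation of $M$ whose quotient is the simple representation $R_s$ at the vertex $4$. If $G_1\not\subset H$, then $T_1\not\subset M'$ by $(*)$. So the $T_j\cap M'$ form a filtration of $M'$ of type $y'=(y_1-s,y_2,\dots,y_n)$. Conversely, we have $M_4=M_a\oplus M_b$, and any filtration of $M'$ of type $y'$ gives one of $M$ of type $y$: replace the space of each term at $4$ by the direct sum of its spaces at $a$ and $b$. These constructions are inverse when $G_1\not\subset H$.

It remains to see that $y_1-s$ is a root. At a general point $T_1\cong R_{y_1}$ maps onto $R_s$, so $\langle y_1,s\rangle\ge1$ by (Q4). Also $\langle s,y_1\rangle=-\kappa(y_1)=0$. Hence $0<q(y_1-s)\le1$, and $y'$ is marked at $1$.

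Suppose $u_n<3$. At a general point $A^n_3+H=W$, and then $\pi$ is surjective. This is immediate except at the vertex $4$, where we use $A^n_3+H=W$ to choose a lift of $\eta$ which is congruent to a lift of $\xi$ modulo $H$. The dimension vector $r$ of the kernel is the indicator function of
\[
 \{b\},\qquad\{2,3,4,a,b\},\qquad\text{or}\qquad\{1,2,3,4,a,b\},
\]
according as $u_n$ is $2$, $1$, or $0$. So $r$ is a root with $(\rho,\kappa)(r)=(0,1)$. The kernel and the $\pi^{-1}(T_j)$ form a filtration of $M'$ of type $(r,y_1,\dots,y_n)$.

Conversely, for a filtration of this type it is an open condition that the quotient of $M'$ by the first term be a ladder representation. When it holds, Lemma~\ref{lem:ladder} and a comparison of dimensions show that the quotient map is $\pi$, for a unique $A^n$ which extends the tower by the letter $u_n$. So $\Xi_n$ is birational to the variety defined in the manner of $\Xi_{n,1}$, but with filtrations of type $(r,y_1,\dots,y_n)$.

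Since $G_1\not\subset H$ at a general point, \eqref{eq:det} shows that $\varphi$ is bijective on $\pi^{-1}(T_1)$. As $\varphi(R_r)$ is not square, $\Ext(R_{y_1},R_r)\neq0$. A family is generically finite over $\Sigma_{n,1}\times X$, which excludes the first case of Lemma~\ref{lem:roots}(2). So $(r+y_1,y_2,\dots,y_n)$ is marked at $1$, and forgetting the first term of the filtration is birational. This proves (b).

\medskip
(c) The restriction is the zero scheme of~\eqref{eq:section}. For fixed $W$, it is the inverse image of the divisor of Lemma~\ref{lem:step} under a fibration with smooth irreducible fibres. So it is reduced, and the components of the two divisors correspond. A component which dominates $\Sigma_{n,i+1}$ has $G_{i+1}\not\subset F_{n-1}$ at its general point. In case (1) of Lemma~\ref{lem:step} it is negligible, and in case (2) it is birational over $\Sigma_{n,i+1}\times X$ to $\Xi_{n,i+1}(u,y',w)$.

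\medskip
(d) Now $H=F_{n-1}=G_{n-1}$. Take a general point of $\Xi_{n,n}$. It is isolated in its fibre over $\Sigma_{n,n}\times X$, and all its subquotients $T_j/T_{j-1}$ are indecomposable. Choose a line $L$ with $W=H\oplus L$ such that each $B^n_k$ is the sum of its intersections with $H$ and $L$. The representation of the ladder is then $M'\oplus M''$, where
\[
 M'=M(H;A^{n-1},H,B^n\cap H)\qquad\text{and}\qquad M''=M(L;0,0,B^n\cap L).
\]
Let $\C^\times$ act by scaling $M''$. This carries $T$ to filtrations of the same type which induce the same flag $G$, and so it moves our point within its fibre. Hence $T$ is fixed, and each $T_j$ is the sum of its intersections with $M'$ and $M''$.

Each subquotient, being indecomposable, comes entirely from $M'$ or entirely from $M''$. Looking at the vertex $0$, we see that it comes from $M'$ if $j<n$ and from $M''$ if $j=n$. Thus $T_{n-1}=M'$. Setting $B^{n-1}=B^n\cap H$ gives a point of $\Xi_{n-1}(u,(y_1,\dots,y_{n-1}),w')$, where $w'$ extends $w$ by one letter. Conversely, a general point of this variety has $B^{n-1}=B^n\cap H$, so $M'$ is a summand as above and we recover a point of $\Xi_{n,n}$. These constructions are inverse, which proves (d).
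\end{proof}

The proof also gives a geometric Littlewood--Richardson rule for three steps. The coefficient of a Schubert class in $[\Omega]\cdot[\Omega']$ is the number of sequences of non-negligible components which end in it. The entries of a plain sequence are drawn from $27$ roots, as many as there are edge labels in the puzzles of~\cite{KZJ}. The role of $E_6$ in those puzzles suggested that a Dynkin quiver should govern the degenerations, but we have not matched the two rules term by term.

The restriction to three steps enters through Lemma~\ref{lem:ladder}. Four steps require a ladder with one more rung, whose quadratic form is no longer positive definite, and we have no substitute for Lemma~\ref{lem:roots} there. Beyond the cases covered by Theorem~\ref{thm:any}, our argument does not decide Sottile's question for such flag varieties.

\begin{thebibliography}{99}

\bibitem{BGP} I.~N. Bernstein, I.~M. Gelfand, and V.~A. Ponomarev, \emph{Coxeter functors and Gabriel's theorem}, Russian Math. Surveys \textbf{28} (1973), no.~2, 17--32.

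\bibitem{Co} I. Coskun, \emph{A Littlewood--Richardson rule for two-step flag varieties}, Invent. Math. \textbf{176} (2009), 325--395.

\bibitem{CV} I. Coskun and R. Vakil, \emph{Geometric positivity in the cohomology of homogeneous spaces and generalized Schubert calculus}, arXiv:math/0610538.

\bibitem{EGSV} A. Eremenko, A. Gabrielov, M. Shapiro, and A. Vainshtein, \emph{Rational functions and real Schubert calculus}, Proc. Amer. Math. Soc. \textbf{134} (2006), 949--957.

\bibitem{HY} R. Hodges and H. Yin, \emph{The weight of three flags}, arXiv:2612.45309.

\bibitem{Kl} S. Kleiman, \emph{The transversality of a general translate}, Compositio Math. \textbf{28} (1974), 287--297.

\bibitem{KZJ} A. Knutson and P. Zinn-Justin, \emph{Schubert puzzles and integrability I: invariant trilinear forms}, arXiv:1706.10019.

\bibitem{La} S. Ladkani, \emph{On derived equivalences of lines, rectangles and triangles}, arXiv:0911.5137.

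\bibitem{LS} A. Lascoux and M.-P. Sch\"utzenberger, \emph{Polyn\^omes de Schubert}, C. R. Acad. Sci. Paris \textbf{294} (1982), 447--450.

\bibitem{Lu} G. Lusztig, \emph{Quivers, perverse sheaves, and quantized enveloping algebras}, J. Amer. Math. Soc. \textbf{4} (1991), 365--421.

\bibitem{MTV} E. Mukhin, V. Tarasov, and A. Varchenko, \emph{The B. and M. Shapiro conjecture in real algebraic geometry and the Bethe ansatz}, Ann. of Math. \textbf{170} (2009), 863--881.

\bibitem{Re} M. Reineke, \emph{Quivers, desingularizations and canonical bases}, in Studies in Memory of Issai Schur, Progr. Math. \textbf{210}, Birkh\"auser, 2003, 325--344.

\bibitem{Ri} C.~M. Ringel, \emph{Tame algebras and integral quadratic forms}, Lecture Notes in Math. \textbf{1099}, Springer, 1984.

\bibitem{RSSS} J. Ruffo, Y. Sivan, E. Soprunova, and F. Sottile, \emph{Experimentation and conjectures in the real Schubert calculus for flag manifolds}, Experiment. Math. \textbf{15} (2006), 199--221.

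\bibitem{So96} F. Sottile, \emph{Pieri's formula for flag manifolds and Schubert polynomials}, Ann. Inst. Fourier \textbf{46} (1996), 89--110.

\bibitem{So97} F. Sottile, \emph{Enumerative geometry for real varieties}, in Algebraic Geometry, Santa Cruz 1995, Proc. Sympos. Pure Math. \textbf{62}, Amer. Math. Soc., 1997; arXiv:alg-geom/9609007.

\bibitem{So99} F. Sottile, \emph{The special Schubert calculus is real}, Electron. Res. Announc. Amer. Math. Soc. \textbf{5} (1999), 35--39.

\bibitem{So00} F. Sottile, \emph{Some real and unreal enumerative geometry for flag manifolds}, Michigan Math. J. \textbf{48} (2000), 573--592.

\bibitem{Va1} R. Vakil, \emph{A geometric Littlewood--Richardson rule}, Ann. of Math. \textbf{164} (2006), 371--421.

\bibitem{Va2} R. Vakil, \emph{Schubert induction}, Ann. of Math. \textbf{164} (2006), 489--512.

\end{thebibliography}

\end{document}
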